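\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\lec}{\lesssim}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title[Large data scattering for the Faddeev model]{Sharp large data scattering for the $2+1$-dimensional equivariant Faddeev model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how far smallness can be removed from the scattering theorem of Geba, Nakanishi, and Zhang for the $2+1$-dimensional equivariant Faddeev model. All data in their critical Besov space evolve globally. The solution scatters in that space, whatever its size, if the second derivatives of the data are $O(r^{-2})$ at infinity. It also scatters if its energy is at most twice that of the harmonic map. Both conditions are optimal: there are smooth data which violate them by an arbitrarily small margin and evolve into a permanent bubble-antibubble pair.
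\end{abstract}

\maketitle

\section{Introduction}

\subsection{Physical background and previous results}
In the Faddeev model \cite{F}, particles are topological solitons of a field ${\bf n}$ with values in $\mathbb S^2$. Its action adds a quartic term of Skyrme type to that of wave maps:
\[
S=\int \frac12\,\p_\mu{\bf n}\cdot\p^\mu{\bf n}+\frac14\,(\p_\mu{\bf n}\wedge\p_\nu{\bf n})\cdot(\p^\mu{\bf n}\wedge\p^\nu{\bf n})\,dg.
\]
On $\R^{2+1}$, Lei-Lin-Zhou \cite{LLZ} obtained global solutions for small, smooth, compactly supported data. In the equivariant class, Geba-Nakanishi-Zhang \cite{GNZ} proved global existence and scattering for small data in critical Besov spaces. Global regularity for large equivariant data in $H^s$ is due to Creek \cite{C} for $s\ge4$ and to Geba-Grillakis \cite{GG} for $s>3$. These two results do not describe the solution for large times.

For the $3+1$-dimensional equivariant Skyrme model, Jeong \cite{Je} recently showed that every finite energy solution scatters to the Skyrmion of its degree. The planar problem is different. At large scales it approaches the energy-critical wave map equation, which has solitons of every size, and whose equivariant solutions resolve into radiation and a finite number of bubbles \cite{DKMM,JL2}. Degree-0 equivariant wave maps scatter below twice the energy of the harmonic map \cite{CKLS}, and the dynamics at that energy were studied in \cite{JL1,R}. Solutions with several concentric bubbles were constructed in higher equivariance classes in \cite{J,HK,KP}.

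\subsection{Motivation and formulation of the problem}
For equivariant maps, the polar angle $u=u(t,r)$ of ${\bf n}$ satisfies
\begin{equation}\label{eq}
\Big(1+\frac{\sin^2u}{r^2}\Big)(u_{tt}-u_{rr})-\Big(1-\frac{\sin^2u}{r^2}\Big)\frac{u_r}{r}+\frac{\sin 2u}{2r^2}\,(u_t^2-u_r^2+1)=0.
\end{equation}
With $s=r^{-1}\sin u$ and $A=1+s^2$, the conserved energy is
\[
E=\int_0^\I e\,dr,\qquad e=\frac r2\left[A(u_t^2+u_r^2)+s^2\right].
\]
As in \cite{GNZ}, we work with degree-0 maps, write $u=rv$, and view $v$ as a radial function on $\R^{4+1}$. We put $\p=(\p_t,\na)$ and
\[
Z=\dot B^1_{2,1}\cap\dot B^0_{2,1}(\R^4),\qquad Z'=\dot B^{1/6}_{6,1}\cap\dot B^{-5/6}_{6,1}(\R^4).
\]
The theorem of \cite{GNZ} asserts that, if $\|\p v(0)\|_Z$ is small, then there is a global solution with $\p v\in C(\R;Z)\cap L^2(\R;Z')$, and it scatters in $Z$.

By Derrick's scaling argument, \eqref{eq} has no nonconstant static solution of finite energy. It is therefore natural to ask whether smallness is needed at all. The possible obstruction comes from the harmonic maps
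\[
Q_\la(r)=Q(r/\la),\qquad Q(r)=2\arctan r,
\]
which are almost static for $\la\gg1$ and have energy $2+O(\la^{-2})$.

\subsection{Main result}
The following theorem answers this question.

\begin{thm}\label{main}
Let $(v(0),\p_tv(0))$ be radial data of any size, decaying as $r\to\I$, with $\p v(0)\in Z$.

i) The equation \eqref{eq} has a unique global solution $u=rv$ with $\p v\in C(\R;Z)$.

ii) Assume that one of the following holds:
\begin{itemize}
\item[(A)] $|u_{rr}(0,r)|+|u_{tr}(0,r)|=O(r^{-2})$ as $r\to\I$;
\item[(B)] $E\le4$.
\end{itemize}
Then $\p v\in L^\I(\R;Z)\cap L^2(\R;Z')$, and there are free waves $v_\pm$ on $\R^{4+1}$ such that
\[
\|\p(v-v_\pm)(t)\|_Z\to0\quad\text{as}\quad t\to\pm\I.
\]

iii) For every $\sigma>0$ there are smooth data in the above class with
\[
|u_{rr}(0,r)|+|u_{tr}(0,r)|=O(r^{-2+\sigma})\qquad\text{and}\qquad E<4+\sigma,
\]
whose solution satisfies, for some scales $1\ll\la(t)\ll\mu(t)\ll t$,
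\begin{equation}\label{pair}
\|u(t)-Q_{\la(t)}+Q_{\mu(t)}\|_{L^\I}\to0\quad\text{as}\quad t\to+\I.
\end{equation}
\end{thm}

\begin{rem}
Condition (A) places no restriction on the energy or on any norm. It holds for all compactly supported data in the Besov class and for all Schwartz data.
\end{rem}

\begin{rem}
Since $\|rv\|_{L^\I}\lec\|\na v\|_{L^2(\R^4)}$, scattering even in $\dot H^1\times L^2$ forces $\|u(t)\|_{L^\I}\to0$. Hence the solutions in iii) do not scatter. The exponent in (A) and the constant in (B) are thus optimal, and both endpoints are included. We do not characterize the scattering data among those which violate both conditions.
\end{rem}

\subsection{Method of proof}
Section 2 uses the change of unknown introduced by Li \cite{L}, and employed in \cite{C,GG,Je}, to prove i) and to reduce ii) to a bound at the level of the energy. Section 3 shows that, if this bound fails, then along a sequence of times an antibubble surrounds a group of bubbles. That section adapts wave map arguments of Christodoulou and Tahvildar-Zadeh \cite{CT}, Struwe \cite{S}, C\^ote-Kenig-Lawrie-Schlag \cite{CKLS}, and Jia-Kenig \cite{JK}.

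A bubble and an antibubble attract each other, and the main issue is whether radiation can keep them apart. Section 4 shows that it cannot under (A). There we couple the virial identity, which needs no description of the motion of the inner bubbles, with the exact nonreflecting boundary condition \cite{AGH} for the linear equation in the neck. The decisive point is that the kernel of this condition is positive. Section 5 treats (B), using a monotone quantity in the spirit of \cite{JL1,R}.

In Section 6 we show that oscillating radiation does keep the pair apart. If the inner scale $\la$ oscillates rapidly, then the mean of $\dot\la^2/\la$ can balance the attraction, as in Kapitza's pendulum. We turn this balance into an exact solution by evolving in $r$ instead of $t$.

Implicit constants may depend on $E$. We write $E(t;r_1,r_2)=\int_{r_1}^{r_2}e\,dr$ and $\p_\pm=\p_t\pm\p_r$. The norms of $L^p(\R^4)$ and $L^2(r\,dr)$ are $\|\cdot\|_p$ and $\|\cdot\|$, and $\|\cdot\|_{(0,\rho)}$ is the latter restricted to $r<\rho$. We fix an even cutoff $\chi$, equal to $1$ on $[0,1]$, nonincreasing on $[1,2]$, and zero beyond. Auxiliary notation is local to each section.

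\section{The semilinear equation and the Besov estimates}

\subsection{The change of unknown}
Let $B=B(r,y)=(1+r^{-2}\sin^2y)^{1/2}$ and
\[
\Psi=r\Phi=\int_0^uB\,dy,\qquad \LL=\p_r^2+\frac1r\p_r-\frac1{r^2}.
\]
Since $r\p_rB=B^{-1}-B$, we have
\begin{equation}\label{dPsi}
\begin{gathered}
\Psi_t=\sqrt A\,u_t,\qquad \Psi_r=\sqrt A\,u_r-\frac1r\int_0^u(B-B^{-1})\,dy,\\
0\le B-1\le B-B^{-1}\le\min\{r^{-1}|\sin y|,\ r^{-2}\sin^2y\}.
\end{gathered}
\end{equation}
A direct computation (see \cite[Section 2.2]{GG}) shows that \eqref{eq} is equivalent to
\begin{equation}\label{semi}
\Psi_{tt}-\LL\Psi=\N(r,\Psi):=\int_0^u(B-B^{-3})\,dy,
\end{equation}
that is, to $\Phi_{tt}-\Delta\Phi=N:=\N/r$ on $\R^{4+1}$. Differentiation gives
\begin{equation}\label{Nb}
0\le\N_\Psi=1-A^{-2}\le2\min\{1,r^{-2},\Phi^2\},\qquad |r\N_r|\le4|\N|,\qquad|\N_{\Psi\Psi}|\le4r^{-2}.
\end{equation}
The wave map equation is \eqref{semi} with $r^{-2}g(\Psi)$ in place of $\N$, where $g(z)=z-\sin z\cos z$. From $1-A^{-2}=2s^2+O(s^4)$ and $|\Psi-u|\lec|\Psi|\Phi^2$ we get
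\begin{equation}\label{wm}
|\N_\Psi-2r^{-2}\sin^2\Psi|\lec\Phi^4,\qquad|\N-r^{-2}g(\Psi)|\lec|\Psi|\Phi^4.
\end{equation}

Let $F(x,\phi)$ denote $N$ or $v-\Phi$ as a function of $\phi=\Phi$, or $\Phi-v$ as a function of $\phi=v$. Each vanishes to third order at $\phi=0$. For $r\ge1$, $r^3F$ is a smooth function of $(r^{-2},r\phi)\in[0,1]\times\R$. For $r\le1$, the formula $\Phi=\int_0^vB(r,ry)\,dy$ and the bound $B\ge1$ show that $F$ is smooth in $(x,\phi)$, with derivatives of polynomial growth. Therefore
\begin{equation}\label{symb}
|\na_x^k\p_\phi^jF|\lec_M\langle x\rangle^{-k}|\phi|^{3-j}\langle\phi\rangle^C\qquad\text{if }\ r|\phi|\le M,\quad j+k\le3.
\end{equation}

\subsection{Estimates in the Besov spaces}
The first step is to pass between $v$ and $\Phi$.

\begin{prop}\label{transfer}
Let $\phi$ be radial and decaying, with $\|\p\phi\|_Z\le M$ at a given time. If $W$ is one of the four Besov spaces defining $Z$ and $Z'$, then
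\[
\|\p[F(x,\phi)]\|_W\lec_M\|\phi\|_\I\,(1+\|\p\phi\|_W).
\]
Moreover, $\p[F(x,\phi)]\in Z$ depends continuously on $\p\phi\in Z$.
\end{prop}

\begin{proof}
We have $\p[F]=F_\phi\,\p\phi+(0,F_x)$ and $\|\langle x\rangle\phi\|_\I\lec M$. By \eqref{symb}, Hardy's inequality, and $\|\na\phi\|_4^2\lec\|\phi\|_\I\|\na^2\phi\|_2$,
\[
\|F_\phi(x,\phi)\|_{L^\I\cap\dot H^2}+\|F_x(x,\phi)\|_{L^{3/2}\cap H^2}\lec_M\|\phi\|_\I.
\]
Both compositions are continuous in these norms, by dominated convergence. The space $L^{3/2}\cap H^2$ embeds in $\dot B^\sigma_{2,1}$ for $0\le\sigma\le3/2$, hence in $W$. We conclude with the product law
\[
\|fh\|_{\dot B^\sigma_{p,1}}\lec\|f\|_{L^\I\cap\dot H^2}\|h\|_{\dot B^\sigma_{p,1}},\qquad2\le p<\I,\quad-2<\sigma<4/p.
\]
To see it, use $f\in L^\I$ when $f$ has the lower frequency and $f\in\dot B^{4/p}_{p,\I}$ when it has the higher one. Estimate the high-high terms in $L^{2p/(p+2)}$ and apply Bernstein's inequality.
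\end{proof}

Next, we recall the endpoint Strichartz estimate \cite{KT} on $\R^{4+1}$, summed over frequencies:
\begin{equation}\label{str}
\|\p\phi\|_{L^\I\dot B^\sigma_{2,q}}+\|\p\phi\|_{L^2\dot B^{\sigma-5/6}_{6,q}}\lec\|\p\phi(0)\|_{\dot B^\sigma_{2,q}}+\|\Box\phi\|_{L^1\dot B^\sigma_{2,q}},\qquad q=1,2.
\end{equation}
We also use the Lorentz space embeddings $\dot B^{1/6}_{6,2}\subset L^{8,2}$ and $L^{4/3,1}\subset\dot B^{-1}_{2,1}$.

\begin{prop}\label{crit}
Part i) of Theorem \ref{main} holds. If, in addition,
\begin{equation}\label{goal}
\p\Phi\in L^\I([0,\I);L^2)\qquad\text{and}\qquad\Phi\in L^2([0,\I);L^8),
\end{equation}
then the conclusions of part ii) hold for positive times.
\end{prop}

\begin{proof}
Proposition \ref{transfer} gives $\p\Phi(0)\in Z$. By \eqref{Nb} and Hardy's inequality, $N$ is globally Lipschitz from $\dot H^1$ to $L^2$. Hence there is a unique global solution with $\p\Phi\in C(\R;L^2)$, and by \eqref{str} it satisfies the bounds \eqref{goal} on compact intervals.

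Consider any interval on which these bounds hold. From \eqref{Nb} and Hardy's inequality,
\[
|\na[N]|\lec\min\{1,\Phi^2\}\Big(|\na\Phi|+\frac{|\Phi|}r\Big),\qquad\|\na[N]\|_2\lec\min\{\|\na\Phi\|_2,\ \|\Phi\|_8^2\|\na^2\Phi\|_2\}.
\]
Gronwall's inequality yields $\p\Phi\in L^\I H^1$ and $N\in L^1H^1$. Consequently $\Phi,\na\Phi\in L^2L^{8,2}$, and $\Phi\in L^\I L^p$ for $4\le p<\I$. By \eqref{Nb}, \eqref{symb}, and H\"older's inequality,
\begin{align*}
\|\na^2[N]\|_2&\lec\|\Phi\|_\I^2\|\na^2\Phi\|_2+\|\Phi\langle\Phi\rangle^C\|_4\|\Phi\|_{W^{1,8}}^2\lec\|\Phi\|_{W^{1,8}}^2,\\
\|N\|_{\dot B^0_{2,1}}&\lec\|\na[N]\|_{L^{4/3,1}}\lec\|\Phi\|_{L^{8,4}}^2\|\na\Phi\|_2.
\end{align*}
Thus $N\in L^1Z$, and \eqref{str} shows that $\p\Phi$ is continuous and bounded in $Z$ and belongs to $L^2Z'$. If the interval is $[0,\I)$, then $\Phi$ also scatters in $Z$, so that $\|\Phi(t)\|_\I\to0$. Since $\|\Phi\|_\I\in L^2_t$, Proposition \ref{transfer} carries these statements, and uniqueness, over to $v$.
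\end{proof}

\section{The analysis for solutions which do not scatter}

\subsection{Conservation laws}
By the radial Sobolev inequality, $\p u$ and $u/r$ are continuous for $r>0$ and bounded on compact time intervals. Also $u\in H^2_{loc}(r>0)$. This justifies the following identities, in which $m=rAu_tu_r$ and $f=\sin u\cos u$, with no boundary terms at $r=0$:
\begin{gather}
e_t=m_r,\qquad m_t-e_r=\tfrac12(1-s^2)(u_r^2-u_t^2)+\tfrac12s^2-2su_r\cos u,\label{em}\\
(rm)_t=\tfrac12\p_r\left[r^2A(u_t^2+u_r^2)-\sin^2u\right]-r\left(u_t^2+(A-1)u_r^2\right),\label{vir}\\
(rAu_tf)_t-(rAu_rf)_r=r\left[(A\cos2u+s^2\cos^2u)(u_t^2-u_r^2)-s^2\cos^2u\right].\label{jk}
\end{gather}
Since $\int_{r_1}^{r_2}|u_r\sin u|\,dr\le E(t;r_1,r_2)$, the function $u$ is bounded. It follows that
\begin{equation}\label{sky}
u^2\lec\Big|\int_0^u|\sin y|\,dy\Big|\le r\,\|su_r\|_{(0,r)},\qquad|\Psi|\le|u|+\|su_r\|_{(0,r)}\lec1.
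\end{equation}
Squaring the identity $\Psi_r+\Psi/r=\sqrt Au_r+r^{-1}\int_0^uB^{-1}dy$ and integrating, we find
\begin{equation}\label{H1}
\|\p\Psi\|_{(0,\rho)}^2+\|\Psi/r\|_{(0,\rho)}^2\lec E(t;0,\rho)+\|u/r\|_{(0,\rho)}^2.
\end{equation}
For $\rho=2$ the right-hand side is $\lec E(t;0,2)$. Indeed, $|u|\lec|\sin u|$ if this energy is small, and otherwise we use \eqref{sky}.

We apply the local energy estimate (see, e.g., \cite{MS})
\[
\theta^{-1/2}\|\p\phi\|_{L^2_{t,x}(|x|<\theta)}\lec\|\p\phi(0)\|_2+\|\Box\phi\|_{L^1L^2}
\]
to $\chi(r)\Phi$ on unit time intervals, and we use $A\le2\theta^{-2}$ for $r\ge\theta$. For intervals with $|J|\ge1$ and for $0<\theta<1$, this gives
\begin{equation}\label{led}
\int_J\|\sqrt Au_t\|_{(0,\rho)}^2\,dt\lec\theta|J|\sup_JE(t;0,2)+\theta^{-2}\int_J\|u_t\|_{(0,\rho)}^2\,dt.
\end{equation}

\subsection{Extracting an antibubble}

\begin{prop}\label{dich}
If \eqref{goal} fails, then, after possibly replacing $u$ by $-u$, there are an integer $j\ge1$ and sequences $1\ll\mu_n\ll t_n$ such that, locally uniformly in $(t,r)\in\R\times(0,\I)$,
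\begin{equation}\label{conv}
u(t_n+\mu_nt,\mu_nr)\to j\pi-Q(r),\qquad E(t_n+\mu_nt;0,\mu_nr)\to2j+1-\cos Q(r).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} We claim that, for $0<\theta<1$,
\begin{equation}\label{ext}
\lim_{M\to\I}\limsup_{T\to\I}E(T;\theta T,T-M)=0,\qquad\lim_{T\to\I}\sup_{r\ge\theta T}|u(T,r)|=0.
\end{equation}
Put $\xi=t-r$, $\eta=t+r$, $\al=\sqrt{e+m}$, and $\beta=\sqrt{e-m}$. The fluxes $\int\al^2d\eta$ and $\int\beta^2d\xi$ along null rays are at most $2E$. Moreover, \eqref{em} gives $|m_t-e_r|\lec\al\beta/r$, whence $|\p_\xi\al|\lec\beta/r$ and $|\p_\eta\beta|\lec\al/r$. In particular, $\beta$ has a limit $\beta_\I(\xi)\in L^2(0,\I)$ as $\eta\to\I$.

Let $\eta_0=(1+\theta)T$ and $a(\xi)=\|\al(\xi,\cdot)\|_{L^2(\eta_0,\I)}$. For $\eta\ge\eta_0$ and $M\le\xi\le(1-\theta)T$ we have $r\simeq\eta$, so
\[
\beta\le\beta_\I+C\eta_0^{-1/2}a(\xi),\qquad a(\xi)\le a(M)+C\int_M^\xi\big(\eta_0^{-1/2}\beta_\I+\eta_0^{-1}a\big)\,d\xi'.
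\]
The energy $E(T;\theta T,T-M)$ is the sum of the fluxes through segments of $\eta=\eta_0$ and $\xi=M$. By Gronwall's inequality it is $\lec a(M)^2+\|\beta_\I\|_{L^2(M,\I)}^2$, and $a(M)\to0$ as $T\to\I$. This proves the first claim. The second follows, because $E(T;T+M,\I)\le E(0;M,\I)$ and $u$ varies by $O(\sqrt{M/T})$ on $|r-T|\le M$.

\emph{Step 2.} Integrate \eqref{vir} against $\chi(r/\theta T)$ over $T/2\le t\le3T$. The boundary terms are $O(\theta T)$, and the cutoff terms are $o(T)$ by \eqref{ext}. Together with \eqref{ext} and \eqref{led}, this shows that
\[
\bar K(t)=\int_0^{t/2}(Au_t^2+s^2u_r^2)\,r\,dr
\]
has mean $o(1)$ on $[T/2,3T]$. As $|rAf\,\p u|\lec(1+r)e$, the same argument applied to \eqref{jk} shows that the bounded function
\[
\mathcal V(t)=\int_0^{t/2}(u_r^2\cos2u+s^2\cos^2u)\,r\,dr
\]
has mean $o(1)$ on $[T,2T]$. By the maximal inequality, there are times $t_n\to\I$ with
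\[
\mathcal V(t_n)\le o(1),\qquad\sup_{0<\tau\le t_n/4}\frac1\tau\int_{|t-t_n|<\tau}\bar K\,dt\to0.
\]
In particular, $\bar K(t_n)\to0$.

\emph{Step 3.} Let $1\ll\rho_n\ll t_n$ and $u_n(t,r)=u(t_n+\rho_nt,\rho_nr)$. Along a subsequence, $u_n$ converges locally uniformly for $r>0$ to a time-independent limit $U$. Since $A\to1$, $U$ is a harmonic map of finite energy, so it equals $k\pi$ or $k\pi\pm Q_\la$. Testing the divergence form of \eqref{eq} with a cutoff times $u_n-U$ gives $\p u_n\to\p U$ in $L^2_{loc}$ of spacetime. As $e_t=m_r$ and $m\to0$ in $L^1_{loc}$, the local energies then converge at each time, locally uniformly in $t$. In particular, $u_n(0)\to U$ in $H^1_{loc}$. If instead $\rho_n\lec1$ or $\rho_n\gtrsim t_n$, then $u(t_n,\rho_n)\to0$, by \eqref{sky} or \eqref{ext}.

Each nonconstant limit, or bubble, carries energy $2$. Hence, along a subsequence, there is a finite maximal family of bubbles with separated scales $\la_{i,n}$. Outside the annuli $\la_{i,n}/M<r<M\la_{i,n}$, the function $\sin u(t_n)$ is uniformly small when $M$, and then $n$, is large. There the integrand of $\mathcal V$ dominates $\frac12(u_r^2+s^2)$. On the other hand, that integrand has zero integral for $u=Q$, by \eqref{jk}. Since $\mathcal V(t_n)\le o(1)$, the bubbles carry all of the energy in $r<t_n/2$, up to $o(1)$.

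If there are bubbles, they cannot all have the same orientation, because $u(t_n,0)=0$ and $u(t_n,t_n/2)\to0$. We may assume that the innermost one is increasing. Taking for $\mu_n$ the scale of the first decreasing one gives \eqref{conv}.

\emph{Step 4.} Suppose that there are no bubbles. Since $E(t;0,t-M)$ is nondecreasing in $t$, \eqref{ext} shows that its supremum tends to $0$ as $M\to\I$. It follows that $\|u(t)\|_\I\to0$ and, by \eqref{dPsi} and \eqref{sky}, that $\|\Psi(t)\|_\I\to0$. Now \eqref{H1} bounds $\|\p\Phi(t)\|_2$, and $\|\Phi\|_4^2\le\|\Psi\|_\I\|\Phi/r\|_2\to0$. On $[T,T']$, \eqref{str} gives
\[
\|\Phi\|_{L^2L^8}\lec1+\|\Phi\|_{L^\I L^4}\|\Phi\|_{L^2L^8}^2.
\]
For large $T$, a continuity argument in $T'$ yields \eqref{goal}.
\end{proof}

By time reversal, part ii) of the theorem follows once \eqref{conv} is excluded. In Sections 4 and 5 we assume \eqref{conv}, use its rescaled variables, and drop the index $n$. Thus $o(1)$ refers to $n\to\I$, and
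\[
\ep=\mu_n^{-1},\qquad s=r^{-1}\sin u,\qquad A=1+\ep^2s^2.
\]
The identities $e_t=m_r$ and \eqref{vir} are unchanged. From now on $x=\log r$. We shall use the following fact: if $y_x=\sin y+d$, $y(x_*)=\pi/2$, and $d$ is small in $L^2$, then
\begin{equation}\label{ode}
|y(x)-Q(e^{x-x_*})|\lec\Big|\int_{x_*}^xd^2\,dx'\Big|^{1/2}.
\end{equation}
This follows from Gronwall's inequality, since the flow contracts exponentially near $\pi$ as $x$ increases and near $0$ as $x$ decreases.

\section{Estimating the incoming radiation}

In this section we derive a contradiction from (A) and \eqref{conv}.

\subsection{Choosing a time and a scale}
Fix a small $\rho_*>0$. For $|t|\le3$, let $\la(t)$ be the largest $r<\rho_*$ at which $u=j\pi-\pi/2$. Then $\ep\lec\la(t)=o(1)$, by \eqref{sky} and \eqref{conv}. For $1\le i<j$, let $x_i(t)$ be the first point at which $u=i\pi$, and put $x_0=-\I$, $x_j=\I$. Define
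\[
d=u_x-\sin(u-(i-1)\pi)\quad\text{on }(x_{i-1},x_i),\qquad1\le i\le j.
\]
Completing the square gives, for $\rho\ge\la(t)$,
\begin{equation}\label{D}
\begin{split}
D(t,\rho):={}&E(t;0,\rho)-2j+1-\cos(j\pi-u(t,\rho))\\
={}&\frac12\int_0^\rho(Au_t^2+\ep^2s^2u_r^2)\,r\,dr+\frac12\int_{-\I}^{\log\rho}d^2\,dx.
\end{split}
\end{equation}
By \eqref{conv}, $D(t,\rho)\to4\rho^2/(1+\rho^2)$. Hence
\[
R(t)=\sup\{\rho\in[\la(t),\rho_*]:\ \la(t)+D(t,\rho)\ge\rho^{7/4}\}
\]
tends to $0$ uniformly.

Let $h(t)=R(t)^{1/16}$, and choose $t_0$ which maximizes $h(t)-|t|/2$ up to the error $\inf h>0$. Then $t_0\to0$ and $h(t)\le2h(t_0)+|t-t_0|/2$. We set
\[
R=(4h(t_0))^{16},\qquad\de=R^{7/8},\qquad\tau=\de^{13/14},\qquad L=\log(1/\de),
\]
so that $R\ll\de\ll\tau\ll R^{1/16}$. By construction,
\begin{gather}
\la(t_0)+D(t_0,R)\gtrsim\de^2,\label{low}\\
\la(t)+D(t,r)\le r^{7/4}\quad\text{in }\ \Omega=\{R\le r\le\rho_*,\ |t-t_0|\le r^{1/16}\}.\label{up}
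\end{gather}
Our goal is to show that both terms in \eqref{low} are $o(\de^2)$.

For $|t-t_0|\le R^{1/16}$, \eqref{sky} shows that the first radius at which $u=\pi/2$ is $\gtrsim\ep/\de$. This radius is at most $\la\le\de^2$. Using also \eqref{ode}, we obtain
\begin{equation}\label{core}
\ep\lec\de^3,\qquad E(t;0,2\ep)\lec\de^2.
\end{equation}
Put $w=j\pi-\Psi$. For $r\ge R$, both $\Psi-u$ and $r(\Psi_r-\sqrt Au_r)$ are $O(\ep^2/r^2)=O(\de^3)$. Therefore \eqref{ode} gives
\begin{equation}\label{neck}
w=2\la/r+O(r^{7/8})=O(r^{3/4})\quad\text{in }\Omega.
\end{equation}

\subsection{The boundary condition in the neck}
The modified Bessel function $K_1$ has no zeros in $|\arg z|\le\pi$, and $K_1(ye^{\pm i\pi})=-K_1(y)\mp i\pi I_1(y)$. Cauchy's formula and the Wronskian identity then give (see also \cite{AGH})
\begin{equation}\label{nu}
\frac{zK_1'(z)}{K_1(z)}=-z-\frac12-\frac12\int_0^\I e^{-zt}\nu(t)\,dt,\qquad\nu(t)=\int_0^\I\frac{2e^{-ty}\,dy}{K_1(y)^2+\pi^2I_1(y)^2}.
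\end{equation}
The function $\nu$ is positive, decreasing, and $O(\langle t\rangle^{-3})$. Expanding at $z=0$ shows that $\int\nu=1$ and $\int t\nu=2$. We extend $\nu$ by zero to $t<0$ and put $\nu_r(t)=r^{-1}\nu(t/r)$. All convolutions are in time.

To discard the remote past, we multiply $w$ by a smooth function of $(t-r)\mu_n/t_n$ which vanishes below $-1/2$ and equals $1$ above $-1/4$. We keep the name $w$, and define $a(t,r)$ by
\begin{equation}\label{a}
ra=r\p_+w+\tfrac12(w+\nu_r*w).
\end{equation}
This quantity vanishes for outgoing free waves. The next result is the only place where (A) is used.

\begin{prop}\label{inc}
For large $n$, we have $3\le a(t,r)\le5$ whenever $R\le r\le8R$ and $|t-t_0|\le2\tau$.
\end{prop}

\begin{proof}
\emph{Step 1.} We first work in the original variables. The function $W=\sqrt r\,\Psi$ solves $\p_-\p_+W=H$, where $H=\sqrt r\,\N-\frac34r^{-3/2}\Psi=O(r^{-3/2})$. Thus
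\[
\p_+W(t,r)=\p_+W(0,t+r)+\int_r^{t+r}H(t+r-\rho,\rho)\,d\rho.
\]
Condition (A) and the finiteness of $E$ imply $\p u(0,r)=O(r^{-1})$. Hence $|\p_+W|+r|\p_r\p_+W|\lec r^{-1/2}$ at $t=0$ for large $r$. For $t\ge0$ and large $t+r$, we infer that $|r\p_+\Psi|\lec1$, and then $|\p_+H|\lec r^{-5/2}$ by \eqref{Nb}. Now differentiate the formula in $t$ and use $2H_t=\p_+H-\frac{d}{d\rho}H$. This gives $|\p\p_+W|\lec r^{-3/2}$.

These bounds are scale-invariant, and $\p_+$ annihilates the cutoff in $t-r$. So, in the rescaled variables, $w$ and $F=(\LL-\p_t^2)w$ satisfy
\begin{equation}\label{apr}
|w|+|r\p_+w|+r^{3/2}|\p\p_+(\sqrt r\,w)|+r^2|F|+r^3|\p_+F|\lec1
\end{equation}
for $t\in\R$ and $R\le r\le1$. In $\Omega$, $r^2F+g(w)$ is $\ep^2/r^2$ times a smooth function of $(\ep^2/r^2,w)$. By \eqref{neck} and \eqref{apr},
\begin{equation}\label{Fb}
|F|+r|\p_+F|\lec r^{-2}(w^2+\ep^2/r^2)\lec r^{-1/2}\quad\text{in }\Omega.
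\end{equation}

\emph{Step 2.} Take Laplace transforms in $t$. By \eqref{nu}, $K_1(zr)\hat a$ is the Wronskian of $K_1(zr)$ and $\hat w$, so that $\p_r(rK_1(zr)\hat a)=rK_1(zr)\hat F$. Regarding $a$ and $F$ as functions of $\eta=t+r$ and $r$, we obtain
\begin{equation}\label{duh}
a(r)=\Pi_{\rho,r}\,a(\rho)-f_{\rho,r},\qquad f_{\rho,r}=\int_r^\rho\Pi_{r',r}F(r')\,dr'.
\end{equation}
Here, with $\kappa(z)=ze^zK_1(z)$,
\[
\Pi_{\rho,r}=\frac{\kappa(\rho\p_\eta)}{\kappa(r\p_\eta)}=\exp\Big(\frac12\int_r^\rho(1-\nu_{r'}*)\,\frac{dr'}{r'}\Big).
\]
Fix $\eta_*$ with $|\eta_*-t_0|\le3\tau$, and let
\[
|f|_\rho=\sup_\eta\,(1+|\eta-\eta_*|/\rho)^{-7/4}|f(\eta)|.
\]
By \eqref{apr} and \eqref{Fb}, $|F(\rho)|_\rho+\rho|\p_+F(\rho)|_\rho\lec\rho^{-1/2}$ for $R\le\rho\le\rho_*$. If $\rho/2\le r\le r'\le\rho$, then $\Pi_{r',r}$ and $r'\p_{r'}\Pi_{r',r}$ are bounded for $|\cdot|_\rho$, since $\nu$ has a moment of order $7/4$. In the present coordinates $2\p_\eta=\p_+-\p_r$. An integration by parts in $r'$ therefore gives
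\begin{equation}\label{fb}
|f_{\rho,r}|_\rho+\rho|\p_\eta f_{\rho,r}|_\rho\lec\rho^{1/2},\qquad\max\{R,\rho/2\}\le r\le\rho.
\end{equation}

\emph{Step 3.} Uniformly in $0<r\le\rho$, we have
\begin{equation}\label{foc}
|(\Pi_{\rho,r}f)(\eta_*)|\lec|f|_\rho+\big(\rho\,|f|_\rho\,|\p_\eta f|_\rho\big)^{1/2}.
\end{equation}
To see this, scale to $\rho=1$. Recall that $\kappa(z)=1+z+O(z^2\log z)$ at the origin and $\kappa(z)\sim\sqrt{\pi z/2}$ at infinity, with expansions that may be differentiated. The part of the multiplier at frequencies $|\om|\lec1$ thus has a kernel which is $O(\langle\eta\rangle^{-23/8})$. For $|\om|\ge1$, the $l$-th derivative of the multiplier is $O(|\om|^{1/2-l})$. Hence the part with $|\om|\simeq2^k$ contributes $O(2^{k/2}\min\{|f|_1,2^{-k}|\p_\eta f|_1\})$. Summing in $k$ gives \eqref{foc}.

Fix a small $\rho_1\le\rho_*$ and iterate \eqref{duh} dyadically from $\rho_1$ down to $r$. By \eqref{fb} and \eqref{foc},
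\[
a(\eta_*,r)=(\Pi_{\rho_1,r}\,a(\rho_1))(\eta_*)+O(\rho_1^{1/2}).
\]
Since $ra=\sqrt r\,\p_+(\sqrt r\,w)+\frac12\nu_r*w$, \eqref{apr} shows that $a(\rho_1)$ is bounded and Lipschitz, uniformly in $n$. By \eqref{conv} and \eqref{apr}, it converges locally uniformly to the constant $Q'(\rho_1)+Q(\rho_1)/\rho_1=4+O(\rho_1^2)$. The operator $\Pi$ preserves constants, so \eqref{foc} gives $a(\eta_*,r)=4+O(\rho_1^{1/2})+o(1)$.
\end{proof}

\subsection{The virial estimate}
Let $J=[t_0-\tau,t_0+\tau]$ and
\[
K(t)=\int_0^{8R}(u_t^2+\ep^2s^2u_r^2)\,r\,dr,\qquad b(t,\rho)=\int_0^\rho rm\,dr.
\]
Suppose that $|t-t_0|\le2\tau$ and $\ep\le\rho\le8R$, and put $\zeta=|\sin u(t,\rho)|+\de$. From $|u_x|\le|\sin u|+|d|$ and Gronwall's inequality, $|\sin u|\lec\min\{1,\zeta\rho/r\}$ for $r\le\rho$. Hence
\begin{equation}\label{b}
|b(t,\rho)|\le\sqrt K\,\|rAu_r\|_{(0,\rho)}\lec\rho\,(|\sin u(t,\rho)|+\de)\sqrt{LK}.
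\end{equation}

\begin{prop}\label{virp}
We have $\la(t_0)=o(\de^2)$ and
\begin{equation}\label{gain}
\int_J(K+\la)\,dt\lec L\,\de^{3+1/14}.
\end{equation}
\end{prop}

\begin{proof}
For $R\le\rho\le8R$ and $|t-t_0|\le2\tau$, \eqref{D} and \eqref{neck} give
\begin{equation}\label{Th}
\Theta:=E(t;0,\rho)-2j+\tfrac12w(t,\rho)^2=D(t,\rho)+O(\de^3).
\end{equation}
Take $\rho=8R$ and evaluate all functions at $r=\rho$. By $e_t=m_r$ and \eqref{vir},
\begin{align*}
\frac d{dt}(\rho\Theta+b)&=-K+\tfrac12\left[\rho^2A(\p_+u)^2-\sin^2u\right]+\rho ww_t\\
&=-K+\tfrac12\left[(\rho\p_+w)^2-w^2+\rho(w^2)_t\right]+O(\de^3).
\end{align*}
Because $\nu_\rho$ is a probability density, \eqref{a} and Jensen's inequality give
\[
(\rho\p_+w)^2\le\tfrac12(w^2+\nu_\rho*w^2)-\rho a\,(w+\nu_\rho*w)+\rho^2a^2.
\]
For $|t-t_0|\le R^{1/16}$ we have $w\ge2\la/\rho-C\de$. The mass of $\nu_\rho$ beyond $\frac12R^{1/16}$ is $O(R^{15/8})=O(R\de)$, so $\nu_\rho*w\ge-C\de$ for $|t-t_0|\le2\tau$. Proposition \ref{inc} now yields
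\begin{equation}\label{mono}
\frac d{dt}(\rho\Theta+b)\le-K-\la+\tfrac14\left[\nu_\rho*w^2-w^2+2\rho(w^2)_t\right]+CR\de.
\end{equation}

Integrate this against $\phi=\chi((t-t_0)/\tau)^2$. By \eqref{b} and \eqref{Th},
\[
\int|\phi'|\,|\rho\Theta+b|\,dt\le\frac12\int\phi K\,dt+C(R\de^2+L\de^4/\tau).
\]
Since $\nu_\rho$ has mean $2\rho$, the bracket in \eqref{mono} contributes $\int w^2\,\Xi\,dt$, where
\[
\Xi(t)=\int\nu_\rho(\sigma)\left[\phi(t+\sigma)-\phi(t)-\sigma\phi'(t)\right]d\sigma.
\]
We have $\|\Xi\|_{L^1}\lec\int\nu_\rho\min\{\sigma^2/\tau,\sigma\}\,d\sigma\lec LR^2/\tau$, and $w^2\lec\de^4/R^2$ for $|t-t_0|\le R^{1/16}$. Outside that interval, $w$ is bounded and $\int|\Xi|\lec\tau R\de$. Altogether,
\[
\int\phi\,(K+\la)\,dt\lec R\de^2+L\de^4/\tau+\tau R\de,
\]
which gives \eqref{gain}.

Finally, $\ell(t)=\int_R^{2R}w\,dr$ satisfies $\ell=2\la\log2+O(R\de)$ and $|\dot\ell|\lec\sqrt K$. Therefore
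\[
|\ell(t_0)|^{3/2}\lec\Big(\frac1\tau\int_J|\ell|\,dt\Big)^{3/2}+\int_J(|\ell|+K)\,dt=o(\de^3).\qedhere
\]
\end{proof}

\subsection{Estimating the energy defect}
Let $J'=[t_0-\de,t_0]$. The function $k(t)=\frac12\int_t^\I\nu$, $t>0$, is a probability density which is $O(\langle t\rangle^{-2})$, and we put $k_\rho=\rho^{-1}k(\cdot/\rho)$. For $R\le\rho\le4R$, let $\gamma=\gamma_\rho=\rho\,w_t(\cdot,\rho)\mathbf 1_J$. Then
\begin{equation}\label{dtn}
\rho w_r+w=\rho a+\tfrac12(w-\nu_\rho*w)-\rho w_t=k_\rho*\gamma-\gamma+O(R)\quad\text{on }J'.
\end{equation}
Indeed, replacing $w(t)$ by $w(\max\{t,t_0-\tau\})$ changes $\nu_\rho*w$ on $J'$ by $O(R\de^2/\tau^2+R\de)=O(R)$, and it turns $\frac12(w-\nu_\rho*w)$ into $k_\rho*\gamma$. By \eqref{gain},
\begin{equation}\label{gam}
\int_R^{4R}\|\gamma_\rho\|_{L^2}^2\,\frac{d\rho}\rho\lec L\,\de^{3+1/14}.
\end{equation}

\begin{prop}\label{equi}
The mean of $D(t,2R)$ over $J'$ is $o(\de^2)$.
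\end{prop}

\begin{proof}
\emph{Step 1.} We claim that each of
\begin{equation}\label{three}
\|\sqrt Au_t\|_{(0,8R)}^2,\qquad\int_{\log2R}^{\log4R}d^2\,dx,\qquad\|u_{xx}-\sin u\cos u\|_{H^{-1}(x<\log4R)}^2
\end{equation}
has mean $o(\de^2)$ over $J'$. For the first, use \eqref{led}, \eqref{core}, and \eqref{gain}. For the second, use \eqref{dtn} and \eqref{gam}, noting that $d=-(w_x+w)+O(\de^2)$ in $L^2$ of this interval.

For the third, $f=\Psi_t$ solves $f_{tt}=\LL f+O(r^{-2})f$. On a dyadic annulus rescaled to unit size, this bounds $f_{tt}$ in $L^2_tH^{-2}$ by $f$ in $L^2_tL^2$. By interpolation, the same norm bounds $f_t$ in $L^2_tH^{-1}$, on any time interval of length at least $1$. Summing the squares over the annuli gives
\[
\int_{J'}\|r^2\Psi_{tt}\|_{H^{-1}(x<\log4R)}^2\,dt\lec\int_{J'}\|\Psi_t\|_{(0,8R)}^2\,dt=o(\de^3).
\]
By \eqref{dPsi} and Hardy's inequality applied to $\int_0^u|\sin y|\,dy$, we have $\|\Psi-u\|_{H^1(dx)}+\|\ep u^2/r\|_{L^2(dx)}\lec\sqrt K$ on $r<8R$. By \eqref{Nb} and \eqref{wm}, $\Psi_{xx}-\sin\Psi\cos\Psi-r^2\Psi_{tt}$ is $O(\ep u^2/r)$ for $r\ge\ep$ and $O(|\Psi|^3)$ for $r\le\ep$. Its norm in $L^2(dx)$ is thus $O(\sqrt K+\de^3)$, by \eqref{H1} and \eqref{core}. This proves the claim.

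By the claim and the maximal inequality, outside a subset of $J'$ of measure $o(\de)$ the quantities \eqref{three} are $o(\de^2)$ and the maximal function of $\mathbf 1_JK$ is at most $\de^{2+1/20}$. As $D(t,2R)\lec\de^2$ on all of $J'$, it suffices to prove $D(t,2R)=o(\de^2)$ along any sequence of such times $t$. At such a time we can write
\[
u_x=p+T_1,\qquad p_x=\sin u\cos u+T_0,\qquad\|T_0\|_{L^2}+\|T_1\|_{L^2}=o(\de)
\]
on $x<\log4R$.

\emph{Step 2.} We show that $p(x_i)=o(\de)$ for $1\le i<j$. Let $\rho=e^{x_i}$, so that $\ep\ll\rho\le\de^2$, and let
\[
y(t',r)=\de^{-1}\big(u(t+\rho t',\rho r)-i\pi\big).
\]
We have $y(0,1)=0$, $|y_x|\le|y|+|d|/\de$, and $y_{t'}\to0$ in $L^2_{loc}$. Hence $y(t')$ is bounded in $H^1_{loc}$, locally uniformly in $t'$. A subsequence converges locally uniformly to a time-independent solution of $\LL y=0$, which must be $c\,(r-1/r)$.

Integrate \eqref{vir} from the axis to the radius $\rho r$. Average over $1\le r\le2$, and over $t'$ with the weight $\chi(t')$. By \eqref{b} and the bound on the maximal function, the resulting mean of $r^2A(u_t^2+u_r^2)-\sin^2u$ is $O(\de^{2+1/20}+\sqrt L\,\de^{2+1/40})=o(\de^2)$. Dividing by $\de^2$ and using weak lower semicontinuity, we get $4c^2\le0$. So $y\to0$. It follows that $\int p\,dx$ and $\int|p_x|\,dx$ over $(x_i,x_i+1)$ are $o(\de)$, which gives the assertion.

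\emph{Step 3.} On $(x_{i-1},x_i)$ put $\tilde u=u-(i-1)\pi$ and $\tilde d=p-\sin\tilde u=d-T_1$. Then
\[
\tilde d_x=-\tilde d\cos\tilde u+T_0-T_1\cos\tilde u.
\]
We end the last interval at a point of $[\log2R,\log4R]$ where $\tilde d=o(\de)$, which exists by Step 1. Then $\tilde d=o(\de)$ at all finite endpoints, and $\tilde d\in L^2$ near $-\I$. By \eqref{ode}, each interval contains a subinterval of bounded length, to the left of which $\cos\tilde u\ge1/2$ and to the right of which $\cos\tilde u\le-1/2$. Integrating inward from both ends gives $\|\tilde d\|_{L^2}=o(\de)$. By \eqref{D}, $D(t,2R)=o(\de^2)$.
\end{proof}

It remains to pass to the time $t_0$. By \eqref{gam}, we can choose $\rho\in[R,2R]$ with $\|\gamma\|_{L^2}^2\lec L\de^{3+1/14}$. On $J'$, \eqref{dtn} and Jensen's inequality give
\[
\dot\Theta=w_t\big(\rho w_r+w+O(\de^3)\big)\le\frac1{2\rho}\,(k_\rho*\gamma^2-\gamma^2)+C|\gamma|.
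\]
Integrate against $\phi(t)=\de^{-1}(t-t_0+\de)\mathbf 1_{J'}$. For $\sigma>0$ we have $\phi(t+\sigma)-\phi(t)\le\min\{1,\sigma/\de\}$, and $\int k_\rho\min\{1,\sigma/\de\}\,d\sigma\lec L\rho/\de$. Hence
\[
\Theta(t_0)\le\frac1\de\int_{J'}\Theta\,dt+C\Big(\frac L\de\|\gamma\|_{L^2}^2+\sqrt\de\,\|\gamma\|_{L^2}\Big)=o(\de^2),
\]
by \eqref{Th} and Proposition \ref{equi}. Thus $D(t_0,R)=o(\de^2)$. Together with Proposition \ref{virp}, this contradicts \eqref{low} and proves ii) under (A).

\section{The analysis at the threshold energy}

We now assume (B) and \eqref{conv}. Letting $r\to\I$ in \eqref{conv} shows that $j=1$ and $E=4$.

\subsection{The shape of the solution}
For $|t|\le2$, let $\pi-\de(t)$ be the maximum of $u(t,\cdot)$, attained at $r_0=e^{x_0}$, and put $d=u_x-\operatorname{sgn}(x_0-x)\sin u$. Completing the square gives
\begin{equation}\label{bog}
\|\sqrt Au_t\|^2+\|\ep su_r\|^2+\int d^2\,dx=2E-4(1+\cos\de)\le2\de^2.
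\end{equation}
If $u$ reached $\pi$ at some radius, the same computation at that radius would force $su_r\equiv0$. Hence $\de>0$, and $\de=o(1)$ by \eqref{conv}.

Let $(\la,\mu)$ be the component of $\{u>\pi/2\}$ which contains $r_0$. There $h=\log\tan(u/2)$ satisfies $h_x=\pm1+d\cosh h$ and $\cosh h\lec1/\de$. So $h\le h(x_0)-|x-x_0|+C|x-x_0|^{1/2}$. This gives $\|\cosh h\|_{L^2}\lec1/\de$, and in turn $h=h(x_0)-|x-x_0|+O(1)$. Consequently $\la\simeq\de r_0$ and $\mu\simeq r_0/\de$. Using \eqref{ode}, \eqref{conv}, and \eqref{sky}, we conclude that
\begin{equation}\label{shape}
u=Q_\la-Q_\mu+O(\de),\qquad\mu=1+o(1),\qquad\la\simeq\de^2,\qquad\ep\lec\la\de.
\end{equation}
Also, $E(t;0,\la/M)\lec M^{-2}+\de^2$ for $M\ge1$.

\subsection{A monotone quantity}
With $q=u_r-s$, the equation reads
\[
(Au_t)_t=q_r+\frac{1+\cos u}r\,q+\ep^2\,\frac{s\cos u}r\,u_t^2+\ep^2s\,(su_r)_r.
\]
For $r\le1$, define
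\[
\varphi=\exp\Big(-\int_r^1(1+\cos u)\frac{d\rho}\rho\Big),\qquad G(t,r)=\int_0^r\chi(2\rho)\,\varphi Au_t\,d\rho.
\]
From \eqref{shape} and $\|s\|\lec1$, we have $\varphi\simeq\min\{1,r^2/\la^2\}$ and $\varphi\sqrt A\lec\min\{1,r/\la\}$. Hence, with $y=r/\la$,
\begin{equation}\label{G}
|G|\lec\de\min\big\{y,\sqrt{\log(2+y)}\big\}.
\end{equation}
In particular, $G(t,1)=o(1)$. For $y$ in a compact subset of $(0,\I)$, we also have $\varphi=\varphi(t,\la)\,y\sin Q(y)+o(1)$.

Write $\chi$ for $\chi(2r)$. Since $\varphi_t=\varphi\int_r^1su_t\,d\rho$,
\begin{align*}
\frac d{dt}G(t,1)={}&-\int\chi_r\varphi q\,dr+\ep^2\int\chi\varphi\,\frac{s\cos u}r\,u_t^2\,dr\\
&-\ep^2\int(\chi\varphi s)_r\,su_r\,dr+\int_0^1su_tG\,dr=:T_1+T_2+T_3+T_4.
\end{align*}
On the support of $\chi_r$ we have $q=-2s+d/r$, so $T_1\le-c$ for a constant $c>0$. As $\ep|s|\le A$, we have $|T_2|\lec\ep\de^2/\la^2=o(1)$.

In $T_3$, the term with $\chi_r$ is $o(1)$, and $(\varphi s)_r=r^{-1}\varphi\,(s+u_r)\cos u$. The region outside $1/M\le y\le M$ contributes $O(\ep\de\la^{-2}(M^{-1}+\de))=O(M^{-1}+\de)$. The remaining region contributes
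\[
-2\varphi(t,\la)\,\frac{\ep^2}{\la^3}\Big(\int_{1/M}^M\cos Q\,\sin^4Q\,\frac{dy}{y^3}+o(1)\Big).
\]
The integral is positive, as the substitution $y\mapsto1/y$ on $(1,M)$ shows, and $\ep^2\lec\la^3$. So $T_3\le o(1)$. Finally, by \eqref{bog} and \eqref{G},
\begin{equation}\label{T4}
|T_4|^2\lec\int_0^{1/\la}\sin^2u\,\Big(\frac G\de\Big)^2\,\frac{dy}{y^3}\lec1,
\end{equation}
and the part of this integral outside $[1/M,M]$ is $O(M^{-1}+\de^2)$.

Integrating in time, we find $\int_0^1|T_4|\,dt\ge c-o(1)$. Let $t_*$ minimize $\int_0^t(|T_4|-c/2)\,dt'$ on $[0,1]$. Then $1-t_*\gtrsim c$, and
\begin{equation}\label{sun}
\frac1{t-t_*}\int_{t_*}^t|T_4|\,dt'\ge\frac c2\qquad\text{for }t_*<t\le1.
\end{equation}

Put $\la_*=\la(t_*)$ and $f_n(\tau,y)=\la_*\de(t_*)^{-1}\Psi_t(t_*+\la_*\tau,\la_*y)$. Since $\|u_t\|=o(1)$, \eqref{shape} implies that $\la(t_*+\la_*\tau)/\la_*\to1$ locally uniformly in $\tau$. By \eqref{bog} and the time derivative of \eqref{semi}, a subsequence of $f_n(\tau)$ converges weakly in $L^2(y\,dy)$ for every $\tau$. The limit $f$ is bounded in that space, uniformly in $\tau\in\R$, and solves
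\[
f_{\tau\tau}+Hf=0,\qquad H=-\LL-8(1+y^2)^{-2}.
\]
The operator $H$ is essentially self-adjoint on $C_0^\I(0,\I)$, and its spectrum is $[0,\I)$ and purely absolutely continuous (see \cite{KST}). Apply the Riemann-Lebesgue lemma to test functions with compact spectral support in $(0,\I)$. By density, $f(\tau)\rightharpoonup0$ as $\tau\to\I$.

By \eqref{T4},
\[
\limsup_n|T_4(t_*+\la_*\tau)|^2\lec\int_0^\I\sin^2Q(y)\,\Big(\int_0^yf(\tau,z)\sin Q(z)\,z\,dz\Big)^2\,\frac{dy}{y^3}.
\]
The right-hand side tends to $0$ as $\tau\to\I$, by dominated convergence. This contradicts \eqref{sun} with $t=t_*+M\la_*$ and $M$ large, and finishes the proof of ii).

\section{The bubble-antibubble pair and the conclusion of the argument}

\subsection{Solving from the axis}
The solution of $(\LL-\p_t^2)\psi=F$ with $\psi=o(r)$ at the axis is given by Riemann's formula,
\[
\KK F(t,r)=\int_0^r\int_\R k(t-t',r,\rho)F(t',\rho)\,dt'd\rho,
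\]
where
\[
k(t,r,\rho)=\frac12\sqrt{\frac\rho r}\,P_{1/2}\Big(\frac{r^2+\rho^2-t^2}{2r\rho}\Big)\mathbf 1_{|t|<r-\rho}.
\]
Here $P_{1/2}(z)=\frac1\pi\int_0^\pi(z+\sqrt{z^2-1}\cos\theta)^{1/2}d\theta$ is the Legendre function. Indeed, $\sqrt r\,\psi$ solves a one-dimensional wave equation with potential $\frac34r^{-2}$, and for functions of the above argument this is Legendre's equation. The integral formula gives
\begin{equation}\label{k}
0\le k\le\tfrac12,\qquad k=\tfrac1\pi\sqrt{(1-t^2/r^2)_+}+O\big(\sqrt{\rho/r}\big).
\end{equation}
For any solution with $\psi=O(r)$ and $\p\psi$ bounded near the axis, we also have
\begin{equation}\label{char}
(\p_r\pm\p_t)(\sqrt r\,\psi)(t,r)=\int_0^r\big(\tfrac34\rho^{-3/2}\psi+\rho^{1/2}F\big)(t\pm(r-\rho),\rho)\,d\rho.
\end{equation}

The cone $\mathcal C=\{r\le t/2\}$ contains the triangle of dependence of each of its points. Hence, by \eqref{k},
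\begin{equation}\label{K}
|\KK F|\le r\,[F]\ \text{ in }\mathcal C,\qquad[F](t):=\int_0^\I\sup_{t/2\le t'\le2t}|\mathbf 1_{\mathcal C}F(t',\rho)|\,d\rho.
\end{equation}

\subsection{The approximate solution}
Fix $0<\al\le\min\{1,\sigma\}/100$. For large $t$, let $L=\log t$ and
\begin{gather*}
\mu=t^{1-2\al},\qquad\om=t^{-1+11\al},\qquad\eta=t^{-9\al},\qquad\theta=\frac{t^{11\al}}{11\al},\\
\la=\frac{2(2+\sin\theta)^2}{\mu\om^2},\qquad h=-\frac{\sin2\theta}{\mu\om}.
\end{gather*}
Then $\dot\theta=\om$, $\la\simeq t^{1-20\al}$, and $\la\om\simeq(\mu\om)^{-1}=\eta$. Each time derivative of $\la$ or $h$ costs a factor $\om$. Since $\frac d{dt}\sqrt\la=\sqrt{2/\mu}\,(\cos\theta+O(\eta))$, we obtain the balance
\begin{equation}\label{bal}
a:=\dot h+\frac{\dot\la^2}{2\la}=\frac2\mu+O\Big(\frac\eta\mu\Big).
\end{equation}

\begin{prop}\label{app}
For large $t$ there is a function $w$ on $\mathcal C$, with $w/r$ smooth on $\R^{4+1}$, such that
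\begin{equation}\label{w}
|\p_t^kw|\lec\om^kL^2\eta\min\{1,\om r\},\qquad|\p w|\lec L^2\mu^{-1}(1+\om r)^{-1/2}.
\end{equation}
Moreover, $U=\chi(8r/t)(Q_\la+w-Q_\mu)$ satisfies
\begin{equation}\label{res}
\big[(\LL-\p_t^2)U+\N(r,U)\big]\lec t^{-1-\al},\qquad\big[\p_t^k(\LL-\p_t^2)U\big]\lec t^{-2+32\al}\quad(k=1,2).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} Let $y=r/\la$, $\phi=\sin Q(y)$, and $V=2r^{-2}\sin^2Q_\la=8\la^2(\la^2+r^2)^{-2}$. Define
\[
W_1=-\phi\int_0^y\frac1{z\phi(z)^2}\int_0^z\phi(z')^2z'\,dz'dz,\qquad W_2=y-W_1+yW_1'.
\]
These functions are smooth and odd, and $W_1=O(y^3)$ at the origin. At infinity $W_1=y-y\log y+O(y^{-1}\log^2y)$, so $W_2=O(y^{-1}\log^2y)$. Both expansions may be differentiated. Furthermore,
\[
\la^2(\LL+V)W_1=-\phi,\qquad\la^2(\LL+V)\frac y2=\phi+y\phi'.
\]
Consequently, $(\LL+V)(\la\ddot\la W_1+\dot\la^2y/2)=\p_t^2Q_\la$. We set
\[
P=\la\dot\la W_1+rh,\qquad Y=P+\KK P_{tt},\qquad w=Y_t+\dot\la^2W_2.
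\]
Since $P_t+\dot\la^2W_2=\la\ddot\la W_1+\dot\la^2y/2+ar$, we get
\begin{equation}\label{weq}
(\LL+V-\p_t^2)w=\p_t^2Q_\la+Var+V\KK P_{ttt}-\p_t^2(\dot\la^2W_2).
\end{equation}

\emph{Step 2.} The term $\dot\la^2W_2$ satisfies \eqref{w}, because $|W_2|\lec L^2y/(1+y^2)$ in $\mathcal C$. For the other term, let $S=\LL P=(\LL-\p_t^2)Y$. Then
\[
|\p_t^k(r\p_r)^lS|\lec\frac{\om^k\eta}{r+\la},\qquad Y=\KK S+\frac{2r}\pi\int_{-1}^1h(t+rz)\sqrt{1-z^2}\,dz.
\]
By \eqref{K} and \eqref{char}, $r^{-1}|\p_t^kY|+|\p\p_t^kY|\lec\om^k\eta L$. This gives \eqref{w}, except for the bound on $\p w$ when $r>1/\om$.

For that bound, apply \eqref{char} to $Y_t$. On the portion $\rho>1/\om$ of the characteristic, write $S_t=\pm(S_r-\frac d{d\rho}S)$ and integrate by parts. Every term is then $O(\eta L\sqrt\om)$. Thus $|\p Y_t|\lec\eta L\sqrt{\om/r}$, as required.

\emph{Step 3.} Let $\beta=w-Q_\mu$, so that $|\beta|\lec\min\{1,L^2r/\mu\}$. We use $\LL Q_\la+r^{-2}g(Q_\la)=0$, \eqref{weq}, and the addition formula for the sine. They show that the wave map error $(\LL-\p_t^2)(Q_\la+\beta)+r^{-2}g(Q_\la+\beta)$ equals
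\begin{multline*}
\p_t^2Q_\mu+V(ar-Q_\mu)+V\KK P_{ttt}-\p_t^2(\dot\la^2W_2)\\
+r^{-2}\big(\sin2Q_\la\sin^2\beta-2g(\beta)\sin^2Q_\la\big)+r^{-2}\big(g(\beta)+g(Q_\mu)\big).
\end{multline*}
We estimate the norms $[\,\cdot\,]$ of these six terms.
\begin{itemize}
\item The first is $O(L\mu/t^2)=O(Lt^{-1-2\al})$.
\item The second is $O(\eta/\mu)$, by \eqref{bal}, $Q_\mu=2r/\mu+O(r^3/\mu^3)$, and $\int Vr\,dr=4$.
\item Since $|\KK P_{ttt}|\lec r^3\om^3\eta L$, the third and fourth are $O(L^3\eta^2/\mu)$.
\item The fifth term is pointwise $O(\phi\beta^2/r^2)$, which gives $O(L^5\eta^2/\mu)$.
\item The sixth term is pointwise $O(|w|(w^2+Q_\mu^2)/r^2)$, which gives $O(L^6\eta/\mu)$.
\end{itemize}
As $\eta/\mu=t^{-1-7\al}$, all of these are $O(t^{-1-\al})$.

For $r\simeq t$, \eqref{w} gives $|Q_\la+\beta|+t|\p(Q_\la+\beta)|\lec t^{-\al}$. So the cutoff also contributes $O(t^{-1-\al})$. Since $|U|\lec\min\{1,r/\la\}$, \eqref{wm} shows that replacing $r^{-2}g$ by $\N$ costs $O(\la^{-3})$. This proves the first bound in \eqref{res}.

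The second bound needs no cancellation. Since $(\LL-\p_t^2)Y_t=S_t$, the estimates of Step 2 show that each of the terms produced by $Q_\la$, $Q_\mu$, $Y_t$, $\dot\la^2W_2$, and the cutoff has norm $O(L^C\om/\la)=O(L^Ct^{-2+31\al})$.
\end{proof}

\subsection{The exact solution}
Let $T$ be large. For $t\ge0$, put
\[
F=-(1-\chi(t/T))\big((\LL-\p_t^2)U+\N(r,U+\psi)\big),
\]
and extend $F$ as an odd function of $t$. Since $\N$ is globally Lipschitz, the Volterra equation $\psi=\KK F$ has a unique locally bounded solution on $\R\times[0,\I)$. It is obtained by iteration on the sets $\varrho:=|t|+r\le M$. It vanishes for $\varrho\le T$, and differentiating the equation shows that each $\p_t^k\psi$ is locally $O(r)$.

The function $\Psi=U+\psi$ solves \eqref{semi} for $t>2T$. All time derivatives of $\Phi=\Psi/r$ are locally bounded there, so elliptic regularity for $\Delta\Phi=\Phi_{tt}-N$ shows that $\Phi$ is smooth.

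\begin{prop}\label{corr}
If $T$ is large, then, with constants independent of $T$,
\begin{equation}\label{psi}
|\psi|\lec r\varrho^{-1-\al},\qquad|\p\psi(3T,r)|\lec(T+r)^{-1-\al}.
\end{equation}
Moreover, $\p\p_t^k\psi(3T,r)=O(r^{-2+32\al})$ as $r\to\I$, for $k=1,2$.
\end{prop}

\begin{proof}
\emph{Step 1.} We begin in $\mathcal C$. As long as $|\psi|\le r/t$, \eqref{wm} gives, for $0\le z\le1$,
\[
\N_\Psi(r,U+z\psi)\lec V_*:=r^{-2}\sin^2U+t^{-2}+(r+\la)^{-4}.
\]
We have $[rV_*]\lec1$, by \eqref{w} and because $\la$ and $\mu$ vary by bounded factors on $[t/2,2t]$. On a triangle of dependence with apex at time $t$, let $M(r)$ be the supremum of $|\psi|/r$ at radius $r$. By \eqref{k} and \eqref{res},
\[
M(r)\lec t^{-1-\al}+\int_0^r\rho\,(\sup V_*)\,M(\rho)\,d\rho.
\]
Gronwall's inequality and continuity in $r$ give $|\psi|\lec rt^{-1-\al}$ and $[F]\lec t^{-1-\al}$ in $\mathcal C$.

\emph{Step 2.} In the region $r\ge|t|/2$ we have $U=0$ and $|F|\lec|\psi|^3/r^2$. Let $M$ now be the supremum of $r^\al|\psi|$ over the compact set $|t|/2\le r\le r_1$. For dyadic $D$,
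\begin{equation}\label{FD}
\int_0^{r_1}\sup_{\{t:\,\varrho\simeq D\}}|F(t,r)|\,dr\lec(1+T^{-2\al}M^3)D^{-1-\al}.
\end{equation}
Because $F$ is odd in time, we may subtract $k(t,r,\rho)$ from the kernel $k(t-t',r,\rho)$. By \eqref{k}, the difference is $O(\min\{1,\sqrt{(|t'|+\rho)/r}\})$. Hence, for $r\le r_1$,
\[
|\psi(t,r)|\lec(1+T^{-2\al}M^3)\sum_D\min\{1,\sqrt{D/r}\}\,D^{-\al}\lec(1+T^{-2\al}M^3)\,r^{-\al}.
\]
By continuity in $r_1$, $M\lec1$. This proves the first bound in \eqref{psi}.

On a characteristic which meets the axis at time $t_1$, we have $\varrho\simeq|t_1|+\rho$. So \eqref{char} and \eqref{FD} yield
\[
|\p(\sqrt r\,\psi)|\lec\min\{r,\Lambda\}^{1/2}\Lambda^{-1-\al},\qquad\Lambda=T+\big||t|-r\big|.
\]
This gives the second bound in \eqref{psi}.

\emph{Step 3.} From now on, constants may depend on $T$. In $\mathcal C$ we have $|\p_t^kU|\lec\om\min\{1,r/\la\}$ for $k\ge1$. Take $k=1$ and then $k=2$. By \eqref{Nb} and \eqref{res}, for $t\ge4T$,
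\[
\p_t^kF=-\N_\Psi\,\p_t^k\psi+F_k,\qquad[F_k]\lec t^{-2+32\al}.
\]
The argument of Step 1 gives $r^{-1}|\p_t^k\psi|+[\p_t^kF]\lec t^{-2+32\al}$ in $\mathcal C$.

For $r\ge|t|/2$, Step 2 gives $|\psi_t|\lec(r\Lambda)^{-1/2}$. There $r^2|F_t|\lec|\psi_t|$ and $r^2|F_{tt}|\lec|\psi_{tt}|+\psi_t^2$, apart from bounded terms supported in $|t|\le2T$. Apply \eqref{char} to $\psi_t$. The part of the characteristic in $r\le|t|/2$ contributes $O(\langle t_1\rangle^{-3/2+32\al})$. On the rest $\rho\gtrsim|t_1|$, and the contribution is $O(\langle t_1\rangle^{-3/2})$. Hence
\[
|\p(\sqrt r\,\psi_t)|\lec\Lambda^{-3/2+32\al}.
\]
In particular, $|\psi_{tt}|\lec(r\Lambda)^{-1/2}$, and the same argument applies to $\psi_{tt}$. Setting $t=3T$ finishes the proof.
\end{proof}

We can now prove part iii) of Theorem \ref{main}. We take the data of $\Psi$ at $t=3T$ and translate that time to the origin.

The data are smooth. By \eqref{psi}, $\p\Phi=O(r^{-2-\al})$ at infinity, so $\p\Phi\in L^p(\R^4)$ for some $p<2$. Using \eqref{semi} to express $\Psi_{rr}$, Proposition \ref{corr} shows that all second and third derivatives of $\Psi$ are $O(r^{-2+32\al})$. Hence $\p\Phi\in L^p\cap H^2\subset Z$, and $\p v\in Z$ by Proposition \ref{transfer}. As $u$ is a smooth function of $(r^{-2},\Psi)$ for $r\ge1$, we also have $|u_{rr}|+|u_{tr}|=O(r^{-2+\sigma})$. By uniqueness in light cones, $\Psi$ corresponds to the solution of part i).

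Next, $|\Phi|\lec\min\{1/\la,1/r\}$, so \eqref{dPsi} gives
\[
E=\tfrac12\big(\|\p\Psi\|^2+\|r^{-1}\sin\Psi\|^2\big)+O(\la^{-2}).
\]
At $t=3T$, the bounds \eqref{w} and \eqref{psi} give
\[
\|\p w\|_{(0,t/2)}^2+\|w/r\|_{(0,t/2)}^2\lec L^5\eta t/\mu=L^5t^{-7\al},\qquad\|\p\psi\|+\|\psi/r\|\lec T^{-\al}.
\]
The kinetic energy of the two bubbles in $r\le t/2$ is $O(Lt^{-4\al})$, the cutoff contributes $o(1)$, and $\la/\mu\to0$. Therefore $E\to4$ as $T\to\I$, and we fix $T$ so that $E<4+\sigma$.

Finally, $w$, $\psi$, $\Psi-u$, and $(1-\chi(8r/t))(Q_\la-Q_\mu)$ tend to zero uniformly as $t\to\I$. This gives \eqref{pair} and completes the proof of Theorem \ref{main}.

\end{document}
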